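\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Ha}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\nn}{\mathbf n}
\newcommand{\en}{\mathbf e_n}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\step}[1]{\par\smallskip\noindent\textsc{Step #1.}\ }

\begin{document}
\title[The Gibbs--Thomson law for rough potentials]{The Gibbs--Thomson law
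for phase fields with rough chemical potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the sharp interface limit of phase fields with bounded
Cahn--Hilliard energy satisfies the Gibbs--Thomson law whenever the chemical
potentials converge weakly in $W^{1,p}$ with $p\ge1$, weakly in $W^{s,p}$ with
$sp>1$, or uniformly to a continuous function. The range of Sobolev exponents
is optimal. The dimension $n$ is arbitrary and nothing is assumed about the
multiplicity of the limit. R\"oger and Tonegawa had proved the law for
$W^{1,p}$ with $p>n$ and conjectured it for $p>n/2$. We also show that a bound
in $W^{1,1}$ suffices for the integrality of the limit interface.

As an application, limits of solutions of the Cahn--Hilliard equation satisfy
the Gibbs--Thomson law almost everywhere, in every dimension.
\end{abstract}
\maketitle

\section{Introduction}
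A mixture that separates into two phases can be described by an order
parameter that changes rapidly across thin layers, or by a hypersurface. In
the second description local equilibrium is expressed by the
\emph{Gibbs--Thomson law}, which makes the mean curvature of the phase boundary
proportional to the chemical potential. One expects to recover this law from
the first description as the layers become thin. There are two obstacles.
Several layers may fall onto the same hypersurface, and in evolution problems
the chemical potential is controlled only in a weak norm.

In this paper we determine the Sobolev spaces in which weak convergence of the
chemical potentials implies the law. They are exactly those whose elements have
traces on hypersurfaces.

\subsection{Diffuse interfaces and the Gibbs--Thomson law}
Let $\Omega\subset\R^n$, $n\ge2$, be bounded and open, and let
$W(s)=\frac14(1-s^2)^2$. The Cahn--Hilliard energy and the chemical potential
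of a phase field $v$ are
\[
 E_\eps(v)=\int_\Omega\Big(\frac\eps2|\nabla v|^2+\frac1\eps W(v)\Big)dx,
 \qquad L_\eps v=-\eps\Delta v+\frac1\eps W'(v).
\]
If $E_\eps(u_\eps)$ is bounded and $u_\eps\to u$ in $L^1$, then
$u\in BV(\Omega;\{\pm1\})$, see \cite{Mod87}. The \emph{phase boundary} is
$\Sigma=\Omega\cap\partial^*\{u=1\}$. If $L_\eps u_\eps\to f$, the expected
limit equation is
\begin{equation}\label{eq:GT}
 \sigma H=f\quad\text{on }\Sigma,\qquad
 \sigma=\int_{-1}^1\sqrt{W(s)/2}\,ds=\frac{\sqrt2}3,
\end{equation}
where $H$ is positive when $\{u=1\}$ is a ball.

\subsection{Main results}
A set is \emph{$C^2$-rectifiable} if countably many $C^2$ hypersurfaces cover
$\Ha^{n-1}$-almost all of it. These hypersurfaces determine its mean curvature
almost everywhere. For phase boundaries this curvature agrees with the
generalized mean curvature of \cite{Ro04,RT} whenever the latter is defined,
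see Appendix~\ref{app}.

\begin{theorem}\label{thm:main}
Let $u_\eps\in W^{1,2}(\Omega)$ satisfy $E_\eps(u_\eps)\le\Lambda$ and
$u_\eps\to u$ in $L^1(\Omega)$, and let $L_\eps u_\eps=f_\eps$ in the sense of
distributions. Assume one of the following:
\begin{enumerate}
\item[(a)] $f_\eps\wto f$ weakly in $W^{1,p}(\Omega)$, where $1\le p<\infty$;
\item[(b)] $f_\eps\wto f$ weakly in $W^{s,p}(\Omega)$, where $0<s<1$ and
$1/s<p<\infty$;
\item[(c)] $f_\eps\to f$ locally uniformly, and $f$ is continuous.
\end{enumerate}
Then $\Sigma$ is $C^2$-rectifiable, $\Ha^{n-1}$-almost every point of $\Sigma$
is a Lebesgue point of $f$, and
\[
 \sigma H=f\qquad\Ha^{n-1}\text{-almost everywhere on }\Sigma.
\]
\end{theorem}

\begin{remark}[Optimality]
On $\Omega=\{\frac12<|x|<2\}$ let $u_\eps=\phi_0((1-|x|)/\eps)$ with
$\phi_0(t)=\tanh(t/\sqrt2)$. Then $H=n-1$ and
$f_\eps=(n-1)|x|^{-1}\phi_0'((1-|x|)/\eps)$. By interpolation,
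$\|f_\eps\|_{W^{s,p}}\le C\eps^{1/p-s}$ for $0\le s\le1$. Thus $f_\eps\wto0$ in
$W^{s,p}$ whenever $0<s<1$ and $sp\le1$, and \eqref{eq:GT} fails. So for
$0<s\le1\le p<\infty$, weak convergence in $W^{s,p}$ implies \eqref{eq:GT} if
and only if $sp>1$ or $s=p=1$. The same example shows that boundedness in
$W^{1,1}\cap L^\infty$ is not enough.
\end{remark}

In case (a) we also describe the limit of the interfacial energy
(Theorems~\ref{thm:int} and \ref{thm:mult}). It is an integral varifold, and it
has multiplicity one almost everywhere on $\Sigma\cap\{f\ne0\}$. The exponent
$p=2$ is the one provided by the Cahn--Hilliard equation, which we treat in
Section~\ref{sec:CH}.

\subsection{Related results and main techniques}
Luckhaus and Modica \cite{LM} obtained \eqref{eq:GT} for volume constrained
minimizers. Without minimality, layers can pile up. Hutchinson and Tonegawa
\cite{HT} proved integrality of the limit varifold for constant potentials.
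Tonegawa \cite{To05} extended this to $W^{1,p}$ with $p>n/2$ and obtained
$N\sigma H=f$, where $N$ is the multiplicity. Chen \cite{Che} derived a varifold
form of the law for the Cahn--Hilliard equation, without integrality.

R\"oger and Tonegawa \cite{RT} removed the factor $N$ for $p>n$. Their barrier
argument uses the continuity of $f$, and they conjectured in
\cite[Remark 1.2]{RT} that $p>n/2$ is enough. That is the range of Sch\"atzle's
theorem \cite{Sch01} on sequences of hypersurfaces; see also \cite{Bel} for
hypersurfaces with curvature bounds. We know of no extension of \cite{RT} to
any $p\le n$. Theorem~\ref{thm:main} contains the conjecture, and shows that
$n/2$ is not the threshold.

Integrality is also known under bounds of Willmore type
\cite{RS,NW,FI}. The recent work of Freguglia and Inversi \cite{FI} covers all
dimensions under the bound $\int f_\eps^2\le C\eps$, which forces $f=0$. Our
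proof of integrality has the same outline as theirs: a rate for the positive
part of the discrepancy, a monotonicity formula at almost every point, and
slicing. The slicing argument goes back to Pigati and Stern \cite{PS} and uses
Allard's strong constancy lemma \cite{All,DDG}. What we add here is a version of
Modica's gradient bound \cite{Mod85} with an error term in $W^{1,1}$
(Lemma~\ref{lem:modica}). It uses the explicit form of $W$, and we do not treat
other potentials.

The main new step replaces the barriers of \cite{RT}. We use $u_\eps$ as an
\emph{obstacle} and minimize a penalized energy among the functions below it.
The penalty presses a single layer against the outermost layer of $u_\eps$. In
the limit this layer has multiplicity one, its curvature is at least $f/\sigma$,
and it coincides with $\Sigma$ on a set of positive measure. Menne's theorem
\cite{Men} transfers the inequality to $\Sigma$. The argument needs no pointwise
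control of $f_\eps$, and it applies to supersolutions. It is reminiscent of the
construction of variational mean curvatures in \cite{BGT}.

\subsection{Organization of the paper}
Section~\ref{sec:not} fixes notation and Section~\ref{sec:res} states the
results in full. Section~\ref{sec:loc} formulates the local statements from
which the Gibbs--Thomson law is derived in Section~\ref{sec:proof}. The obstacle
problem is treated in Section~\ref{sec:obst}. It uses the integrality theorem,
which is proved independently in Section~\ref{sec:int}.
Section~\ref{sec:curv} identifies the curvature of the limit varifold, and
Section~\ref{sec:CH} contains the application.

\section{Notations and assumptions}\label{sec:not}
We put $m=n-1$ and $q=n/m$, and write $x=(y,t)\in\R^m\times\R$. The unit ball
$B_1^m\subset\R^m$ has volume $\omega_m$, and $a_\pm=\max(\pm a,0)$. The
parameter $\eps$ runs through a null sequence, and subsequences are not
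relabeled. On rectifiable sets, ``a.e.'' refers to $\Ha^m$. We write
\[
 e_\eps(v)=\frac\eps2|\nabla v|^2+\frac{W(v)}\eps,\quad
 \xi_\eps(v)=\frac\eps2|\nabla v|^2-\frac{W(v)}\eps,\quad
 T_\eps(v)=e_\eps(v)I-\eps\nabla v\otimes\nabla v,
\]
and $E_\eps(v;A)=\int_Ae_\eps(v)$. For smooth $v$ one has
$\dv T_\eps(v)=(L_\eps v)\nabla v$. Let
\[
 G(s)=\begin{cases}(1-s^2)/\sqrt2,&|s|\le1,\\ -\sqrt2(|s|-1),&|s|\ge1,\end{cases}
 \qquad \Phi(s)=\frac1\sigma\int_0^sG_+ .
\]
Then $G\in C^{1,1}$, $|G'|\le\sqrt2$, and $W=G^2/2$ on $[-1,1]$. Moreover
$\Phi(\pm1)=\pm1$ and $\sigma|\nabla\Phi(v)|\le e_\eps(v)$. We denote by
$\mathcal K_\eps$ the fundamental solution of $1-\eps^2\Delta$. It is positive
and has integral one.

\begin{assumption}\label{ass}
The functions $u_\eps\in W^{1,2}(\Omega)$ satisfy $E_\eps(u_\eps)\le\Lambda$ and
$u_\eps\to u$ in $L^1(\Omega)$. The interfacial energy measures
\[
 \mu_\eps=e_\eps(u_\eps)\,\LL^n\res\{|u_\eps|<1\}
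\]
converge to a Radon measure $\mu$ on $\Omega$.
\end{assumption}

The last condition always holds for a subsequence. We write
$Du=2\nu\,\Ha^m\res\Sigma$, with $\nu=0$ off $\Sigma$. At $\Ha^m$-a.e.\ point
off $\Sigma$, the function $u$ has a Lebesgue value $\pm1$.

Given a point $x_0$ and $r>0$, we rescale phase fields, potentials and measures
by
\[
 v^r(x)=v(x_0+rx),\qquad f^r(x)=rf(x_0+rx),\qquad
 \mu^r(A)=r^{-m}\mu(x_0+rA).
\]
The equation $L_\eps v=f$ becomes $L_{\eps/r}v^r=f^r$. In rescaled quantities we
denote $\eps/r$ again by $\eps$.

We use the following standard facts, see \cite{AFP,EG,MZ,Pon}.
\begin{enumerate}
\item[(F1)] If $h\in W^{1,1}_\loc$, then $\Ha^m$-a.e.\ $x$ is a Lebesgue point
of $h$ with $\int_{B_r(x)}|\nabla h|=o(r^m)$. We always use the Lebesgue values.
Strong convergence in $W^{1,1}_\loc$ implies convergence $\Ha^m$-a.e.\ along a
subsequence.
\item[(F2)] If $\lambda(B_r(x))\le Cr^m$ for all balls, then
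$\int|h|\,d\lambda\le C'\|\nabla h\|_{L^1}$ for all $h\in W^{1,1}(\R^n)$.
\item[(F3)] Let $\lambda,\lambda'$ be finite measures. The set of $x$ with
$\lambda(B_r(x))>K\lambda'(B_r(x))$ for some $r\le2$ has $\lambda'$-measure at
most $C_n\lambda(\R^n)/K$. If $\Gamma$ is a Borel set, then
$\lambda(B_r(x))=O(r^m)$ and $\lambda(B_r(x)\setminus\Gamma)=o(r^m)$ for
$\Ha^m$-a.e.\ $x\in\Gamma$.
\item[(F4)] (Kato's inequality.) If $w,g\in L^1_\loc$ and $\Delta w\ge g$, then
$\Delta w_+\ge g1_{\{w>0\}}$. If $V,\Delta V\in L^1_\loc$ are vector valued,
then $\Delta|V|\ge1_{\{V\ne0\}}\Delta V\cdot V/|V|$.
\end{enumerate}

\section{Statement of results}\label{sec:res}
Theorem~\ref{thm:main} follows from a one-sided statement.

\begin{theorem}\label{thm:one}
Let Assumption~\ref{ass} hold, and suppose that $L_\eps u_\eps\ge h$ in the
sense of distributions for some $h\in W^{1,1}_\loc(\Omega)$. Then $\Sigma$ is
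$C^2$-rectifiable and $\sigma H\ge h$ a.e.\ on $\Sigma$.
\end{theorem}

The next two theorems describe $\mu$.

\begin{theorem}\label{thm:int}
Let Assumption~\ref{ass} hold, and let $f_\eps=L_\eps u_\eps$ be bounded in
$W^{1,1}_\loc(\Omega)$.
\begin{enumerate}
\item $\mu=2\sigma N\,\Ha^m\res\Gamma$, where $\Gamma$ is countably
$m$-rectifiable and $N\ge1$ is integer valued. Up to a null set,
$\Sigma=\{x\in\Gamma:N(x)\text{ is odd}\}$.
\item Let $P(x)$ be the orthogonal projection onto $T_x\Gamma$. Then
$\xi_\eps(u_\eps)1_{\{|u_\eps|<1\}}\to0$ in $L^1_\loc$ and
$T_\eps(u_\eps)1_{\{|u_\eps|<1\}}\wto P\mu$. Moreover
$\limsup\sigma\int\zeta|\nabla u_\eps|\le\int\zeta\,d\mu$ for
$0\le\zeta\in C_c^\infty(\Omega)$.
\item If $f_\eps\wto f$ weakly in $W^{1,1}_\loc(\Omega)$, then
\begin{equation}\label{eq:var}
 \int P:DX\,d\mu=\int u\dv(fX)\,dx\qquad\text{for all }X\in C^1_c(\Omega;\R^n).
\end{equation}
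\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:mult}
Let Assumption~\ref{ass} hold, and let $L_\eps u_\eps=f_\eps\wto f$ weakly in
$W^{1,1}(\Omega)$. Then $\Gamma$ is $C^2$-rectifiable, and its mean curvature
vector $\vec H$ has the following properties.
\begin{enumerate}
\item A.e.\ on $\{N\ge3\text{ odd}\}$ we have $\vec H=0$ and $f=0$.
\item A.e.\ on $\{N\text{ even}\}$ we have $\vec H=0$ and $uf\le0$.
\item If $f\in W^{1,p}_\loc$ with $p>2n/(n+2)$, then
$\vec H\in L^1_\loc(\mu)$, and $\vec H$ is the weak mean curvature of $\mu$. If
$n/2<p<n$, then $\vec H\in L^{mp/(n-p)}_\loc(\mu)$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:full}
In Theorem~\ref{thm:int}, suppose in addition that $u_\eps$ is bounded in
$L^\infty_\loc$ or that $f_\eps$ is bounded in $L^{4/3}_\loc$. The latter holds
if $n\le4$, or under a $W^{1,p}$ bound with $p\ge4/3$. Then the restriction to
$\{|u_\eps|<1\}$ can be omitted. Indeed, testing the equation with truncations of
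$\zeta^2(|u_\eps|-1)_+\sign u_\eps$ gives
\[
 \int_{\{|u_\eps|\ge1\}}\zeta^2e_\eps(u_\eps)\le
 C\eps\int|\nabla\zeta|^2(|u_\eps|-1)_+^2+\int\zeta^2|f_\eps|(|u_\eps|-1)_+ .
\]
This tends to zero, since $(|u_\eps|-1)_+\to0$ in $L^4$ and $f_\eps$ is bounded
in $L^q_\loc$. In general the restriction is necessary. For $n\ge5$ and
$0\ne\psi\in C_c^\infty(\R^n;[0,1])$, the functions
$1+\eps^{-m/4}\psi(x/\eps)$ have potentials bounded in $W^{1,1}$, and their
energy concentrates at a point.
\end{remark}

\section{Localization}\label{sec:loc}
We first enclose the potentials between fixed Sobolev functions.

\begin{lemma}\label{lem:env}
Assume {\rm(a)}, {\rm(b)} or {\rm(c)} of Theorem~\ref{thm:main}, and let
$B\Subset\Omega$ be a ball. There are a subsequence $(\eps_l)$ and functions
$\varphi_k,F_k\in W^{1,1}(B)$ with $F_k\to0$ in $W^{1,1}(B)$ such that
\[
 |f-\varphi_k|\le F_k,\qquad|f_{\eps_l}-\varphi_k|\le F_k
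 \qquad\text{a.e.\ in $B$, for all }l\ge k.
\]
In case {\rm(a)} one can take $\varphi_k=f$.
\end{lemma}

\begin{proof}
In case (c) take $F_k=2^{-k}$ and smooth approximations $\varphi_k$ of $f$.

In case (a), $f_\eps\to f$ in $L^1(B)$ and the gradients are equi-integrable.
Hence $(|f_\eps-f|-\delta)_+\to0$ in $W^{1,1}(B)$ for every $\delta>0$. Choose
$\eps_l$ such that $g_l=(|f_{\eps_l}-f|-2^{-l})_+$ has norm at most $2^{-l}$,
and put $F_k=2^{-k}+\sum_{l\ge k}g_l$.

In case (b) we multiply by a cut-off function and work in $\R^n$. Let $\rho_i$ be
a standard mollifier at scale $2^{-i}$. For $g$ in a bounded subset of
$W^{s,p}(\R^n)$, the functions $g_i=g*(\rho_{i+1}-\rho_i)$ satisfy
$\|g_i\|_p+2^{-i}\|\nabla g_i\|_p\le C2^{-is}$. With $\delta_i=2^{-i(s-1/p)}$
this gives $\||g_i|^p\|_{W^{1,1}}\le C\delta_i^p$. Therefore
\[
 |g-g*\rho_k|\le R_k[g]:=\sum_{i\ge k}\big(\delta_i+\delta_i^{1-p}|g_i|^p\big),
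 \qquad\|R_k[g]\|_{W^{1,1}(B)}\le C\delta_k .
\]
Choose $\eps_l$ with $|(f_{\eps_l}-f)*\rho_l|\le2^{-l}$ in $B$. Then take
$\varphi_k=f*\rho_k$ and $F_k=R_k[f]+2^{-k}+\sum_{l\ge k}R_l[f_{\eps_l}-f]$.
\end{proof}

Next we single out the points at which an outermost layer faces the phase
$\{u=1\}$.

\begin{definition}\label{def:exp}
Let $x_0\in\Omega$, let $\nn$ be a unit vector, and choose coordinates with
$\nn=\en$. We call $\nn$ \emph{exposed} at $x_0$ if the following hold.
\begin{enumerate}
\item As $r\to0$, $u^r\to u^0$ in $L^1_\loc$, where $u^0=1$ on $\{t>0\}$ and
$u^0$ is a constant $u^-\in\{\pm1\}$ on $\{t<0\}$.
\item For every $\delta\in(0,1)$,
\begin{equation}\label{eq:dip}
 \lim_{r\to0}\limsup_{\eps\to0}\LL^m\big\{y\in B_1^m:\
 u_\eps^r(y,\cdot)\ge-1+\delta\text{ a.e.\ in }(-\delta,\delta)\big\}=0 .
\end{equation}
\end{enumerate}
\end{definition}

If $u^-=-1$, then (2) follows from (1). So $\nu(x_0)$ is exposed at every
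$x_0\in\Sigma$. Exposed directions remain exposed along subsequences. The
following proposition is the core of the paper.

\begin{proposition}\label{prop:key}
Let the assumptions of Theorem~\ref{thm:one} hold, with $h$ bounded from above.
Let $S\subset\Omega$ be a compact subset of a $C^1$ hypersurface. For a.e.\
$x_0\in S$, every exposed normal $\nn$ at $x_0$, and every $\eta>0$, there is a
$C^2$-rectifiable set $S'\subset S\cap B_\eta(x_0)$ of positive measure with a
unit normal field $\nu'$ such that
\[
 |\nu'-\nn|<\eta,\qquad\sigma\vec H_{S'}\cdot\nu'\ge h\qquad\text{a.e.\ on }S'.
\]
\end{proposition}

For Theorem~\ref{thm:mult} we need two more statements. They are proved in
Sections~\ref{sec:int} and \ref{sec:curv}.

\begin{lemma}\label{lem:hidden}
Under the assumptions of Theorem~\ref{thm:int}, and after passing to a
subsequence, both unit normals are exposed at a.e.\
$x_0\in\Gamma\setminus\Sigma$ with $u(x_0)=1$.
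\end{lemma}

\begin{proposition}\label{prop:curv}
Let $\mu,\Gamma,N,u,f$ be as in Theorem~\ref{thm:int}(3).
\begin{enumerate}
\item If $M$ is a $C^2$ hypersurface, then $N\sigma\vec H_M=f\nu$ a.e.\ on
$M\cap\Gamma$.
\item If $f\in W^{1,p}_\loc$ with $p>2n/(n+2)$, then $f\in L^1_\loc(\mu)$ and
$\mu$ has weak mean curvature $f\nu/(N\sigma)$. If $n/2<p<n$, then
$f\in L^{mp/(n-p)}_\loc(\mu)$.
\end{enumerate}
\end{proposition}

\section{Proof of Theorems \ref{thm:main}, \ref{thm:one} and
\ref{thm:mult}}\label{sec:proof}

\begin{lemma}\label{lem:ae}
Let the assumptions of Theorem~\ref{thm:one} hold. Let $S\subset\Omega$ be a
countably $m$-rectifiable Borel set that has an exposed normal at a.e.\ point.
Then $S$ is $C^2$-rectifiable, and $\sigma\vec H_S(x_0)\cdot\nn\ge h(x_0)$ for
a.e.\ $x_0\in S$ and every exposed normal $\nn$ at $x_0$.
\end{lemma}

\begin{proof}
Replacing $h$ by $\min(h,\ell)$ and letting $\ell\to\infty$, we may assume that
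$h$ is bounded from above. By Proposition~\ref{prop:key}, every Borel subset of
$S$ of positive measure contains a $C^2$-rectifiable set of positive measure. By
exhaustion, $S$ is $C^2$-rectifiable.

By Lusin's theorem, almost all of $S$ is a countable union of compact subsets of
$C^2$ hypersurfaces on which $\vec H_S$ and $h$ are continuous. Apply
Proposition~\ref{prop:key} to each of these sets and let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
Apply Lemma~\ref{lem:ae} with $S=\Sigma$ and $\nn=\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $B\Subset\Omega$ and use Lemma~\ref{lem:env}. For $l\ge k$ we have
$L_{\eps_l}(\pm u_{\eps_l})\ge\pm\varphi_k-F_k$ in $B$. Replacing $u$ by $-u$
changes the sign of $H$. Hence Theorem~\ref{thm:one} shows that $\Sigma\cap B$
is $C^2$-rectifiable and that $|\sigma H-\varphi_k|\le F_k$ a.e.\ on it. Since
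also $|f-\varphi_k|\le F_k$, (F1) gives
\[
 \limsup_{r\to0}\frac1{|B_r|}\int_{B_r(x)}|f-\sigma H(x)|\le2\inf_kF_k(x)=0
\]
for a.e.\ $x\in\Sigma\cap B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
Let $S=(\Gamma\setminus\Sigma)\cap\{u=1\}\cap B$ with $B\Subset\Omega$ a ball.
By Lemmas~\ref{lem:env}, \ref{lem:hidden} and \ref{lem:ae}, the set $S$ is
$C^2$-rectifiable, and $\sigma\vec H\cdot\nn\ge f-F_k$ a.e.\ on $S$ for both
normals $\nn$. Thus $f\le0$ a.e.\ on $S$. The set where $u=-1$ is treated by
symmetry. Together with Theorem~\ref{thm:main}, this shows that $\Gamma$ is
$C^2$-rectifiable.

Proposition~\ref{prop:curv}(1) now gives $N\sigma\vec H=f\nu$ a.e.\ on $\Gamma$.
Off $\Sigma$ this says $\vec H=0$. On $\Sigma$ we also have
$\sigma\vec H=f\nu$, so $(N-1)f=0$. This proves (1) and (2). Statement (3)
follows from Proposition~\ref{prop:curv}(2).
\end{proof}

\section{Proof of Proposition \ref{prop:key}}\label{sec:obst}
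The statement is local. We fix a ball $U\Subset\Omega$ and assume that
$h\in W^{1,1}(\R^n)$, that $h\le\ell$ with $\ell\ge0$, and that
$L_\eps u_\eps\ge h$ near $\overline U$.

\subsection{Reduction to bounded supersolutions}

\begin{lemma}\label{lem:trunc}
For small $\eps$ there are functions $\bar u_\eps,h_\eps$ on $U$ and
$z_\eps\ge0$ on $\R^n$ such that
\begin{gather*}
 -3\le\bar u_\eps\le\min(2,u_\eps+z_\eps),\qquad E_\eps(\bar u_\eps;U)\le C,\\
 L_\eps\bar u_\eps\ge h_\eps,\qquad-7/\eps\le h_\eps\le\ell .
\end{gather*}
Moreover $\bar u_\eps\to u$ in $L^1(U)$, $h_\eps\to h$ in $W^{1,1}(U)$, and
$z_\eps\to0$ in $W^{1,1}(\R^n)$.
\end{lemma}

\begin{proof}
The functions $g=(h+1/\eps)_-$ tend to zero in $W^{1,1}(\R^n)$. Let
$z=z_\eps=\eps\mathcal K_\eps*g$ and $\hat z=\min(z,3)$. Then $z/\eps\to0$ in
$W^{1,1}$. Testing $z-\eps^2\Delta z=\eps g$ with $\hat z$, first for smooth
approximations of $g$, gives
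\begin{equation}\label{eq:z}
 \int\eps|\nabla\hat z|^2+\hat z^2/\eps\le3\int g\to0 .
\end{equation}
Near $\overline U$, the function $\hat u=u_\eps+z$ satisfies
\begin{equation}\label{eq:hatu}
 -\eps^2\Delta\hat u\ge\max(\eps h,-1)-z-W'(u_\eps).
\end{equation}
Where $\hat u<-2$ we have $u_\eps<-2-z$, and hence $-W'(u_\eps)\ge6+z$. By (F4),
$(-2-\hat u)_+$ is subharmonic. It tends to zero in $L^1$, so $\hat u\ge-3$ near
$\overline U$ for small $\eps$.

Put $\bar u_\eps=\min(\hat u,2)$ and $h_\eps=\max(h,-1/\eps)-2\hat z/\eps$.
Since
\[
 W'(u_\eps+z)-W'(u_\eps)-z\ge z^3/4-2z\ge-2\hat z,
\]
the right-hand side of \eqref{eq:hatu} is at least $\eps h_\eps-W'(\hat u)$.
Also $\eps h_\eps\le W'(2)$ for small $\eps$. So (F4) gives
$L_\eps\bar u_\eps\ge h_\eps$.

It remains to bound the energy. We have $\eps^2\Delta\bar u_\eps\le C$. Testing
a mollification of this inequality with $\psi^2(2-\bar u_\eps)$ shows that
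$\bar u_\eps\in W^{1,2}_\loc$ and that
\[
 \int\eps^2\psi^2|\nabla\bar u_\eps|^2\le C\int\big(\eps^2|\nabla\psi|^2+\psi^2\big)
\]
for compactly supported $\psi\in W^{1,2}$. Take $\psi=\zeta\hat z$ with a
cut-off function $\zeta$. By \eqref{eq:z}, the energy of $\bar u_\eps$ in
$U\cap\{z\ge3\}$ tends to zero. On $\{z<3\}$ we have
$e_\eps(\bar u_\eps)\le C(e_\eps(u_\eps)+\eps|\nabla\hat z|^2+\hat z^2/\eps)$,
and \eqref{eq:z} applies again.
\end{proof}

For fixed $r$ we have
$\int\operatorname{ess\,sup}_tz^r_\eps(y,t)\,dy\le\|\partial_tz_\eps^r\|_{L^1}\to0$.
Hence \eqref{eq:dip} passes from $u_\eps$ to $\bar u_\eps$. From now on we write
$u_\eps$ for $\bar u_\eps$.

Along a subsequence, $e_\eps(u_\eps)\LL^n$ converges in $U$ to a measure
$\lambda$. By (F1) and (F3), a.e.\ $x_0\in S\cap U$ satisfies
\begin{equation}\label{eq:gen}
 \lambda^r(B_2\setminus S^r)\to0,\qquad\|h^r\|_{W^{1,1}(B_2)}\to0
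 \qquad\text{as }r\to0,
\end{equation}
where $S^r=(S-x_0)/r$. We fix such a point and an exposed normal $\nn=\en$. Since
$S$ lies in a $C^1$ hypersurface, $\lambda^r(B_2\cap\{|t|\ge\tau\})\to0$ for
every $\tau>0$.

\subsection{Construction of the comparison functions}
Let $Z=B_1^m\times(-1,1)$, and let $r$ be so small that $B_{2r}(x_0)\subset U$
and $r\ell\le1$. Put
\[
 a(t)=\sigma\Big(1+\frac t2\Big),\qquad
 \Psi(s_1,s_2)=\int_{s_2}^{s_1}\big(\Phi(s_1)-\Phi(s)\big)\,ds\ \ge0 .
\]
Then $\Psi(s,s)=0$ and $\Psi(1,-1)=2$. The weight is chosen so that
\begin{equation}\label{eq:a}
 2\int_{-1}^0a<2\sigma<2\int_0^1a .
\end{equation}
Let $v^r_\eps$ minimize
\[
 J(v)=E_\eps(v;Z)+\int_Z\big[h^r_\eps\,(u^r_\eps-v)+a(t)\Psi(u^r_\eps,v)\big]\,dx
\]
among all $v\in W^{1,2}(Z)$ with $-3\le v\le u_\eps^r$. No boundary condition is
imposed. A minimizer exists by the direct method.

The function $u^r_\eps$ is a supersolution and the constant $-3$ is a
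subsolution of the Euler--Lagrange equation of $J$. Therefore the constraints
do not contribute to this equation. This is the variational form of Perron's
method \cite[Theorem I.2.4]{Str}: one varies $v$ along
$\min(u^r_\eps,\max(-3,v+s\zeta))$ with $\zeta\in C_c^\infty(Z)$, and the
truncated parts have the right sign up to $o(s)$. Thus
\begin{equation}\label{eq:EL}
 L_\eps v^r_\eps=h^r_\eps+k^r_\eps\ \text{ in }Z,\qquad
 k^r_\eps=a\,\big(\Phi(u^r_\eps)-\Phi(v^r_\eps)\big)\in[0,3\sigma].
\end{equation}

\begin{lemma}\label{lem:single}
We have
\[
 \lim_{r\to0}\limsup_{\eps\to0}\Big(\|v^r_\eps-\sign t\|_{L^1(Z)}
 +\big(E_\eps(v^r_\eps;Z)-2\sigma\omega_m\big)_+\Big)=0 .
\]
\end{lemma}

\begin{proof}
Otherwise there is a diagonal sequence $(r_j,\eps_j)$ along which the bracket
stays away from zero and the following hold, with the obvious notation:
\begin{itemize}
\item $u_j\to u^0$ and $h_j\to0$ in $L^1(B_2)$;
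\item $E_{\eps_j}(u_j;Z\cap\{t>\tau\})\to0$ for each $\tau>0$;
\item for each $\delta$, the measure of the set in \eqref{eq:dip} tends to zero.
\end{itemize}
Testing $L_{\eps_j}u_j\ge h_j$ with $\zeta^2(u_j+1)_-$ as in
Remark~\ref{rem:full} shows that $E_{\eps_j}(u_j;Z\cap\{u_j<-1\})\to0$. Put
$c_-=(1+u^-)\int_{-1}^0a$. By \eqref{eq:a}, $c_-<2\sigma$.

\step1 Let $\phi_j=\phi_j(t)\in[-1,1]$ be one-dimensional profiles with
$\phi_j=-1$ for $t\le\tau$, $\phi_j=1$ for $t\ge2\tau$, and energy tending to
$2\sigma$. The function $\min(u_j,\phi_j)$ is admissible, and
$\{u_j<\phi_j\}\subset\{u_j<-1\}\cup\{t>\tau\}$. Comparing with it and then
letting $\tau\to0$ gives
\begin{equation}\label{eq:upper}
 \limsup_jJ(v_j)\le\omega_m(2\sigma+c_-).
\end{equation}
In particular the energies of $v_j$ are bounded. Along a subsequence, $v_j\to v$
in $L^1(Z)$ with $v\in\{\pm1\}$.

\step2 We pass to a further subsequence such that, for a.e.\ $y$, the slices of
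$u_j$ and $v_j$ converge in $L^1(-1,1)$ and there are $t_j\to0$ with
$\limsup v_j(y,t_j)\le-1$. The last property follows from $v_j\le u_j$,
\eqref{eq:dip} and the Borel--Cantelli lemma. Consider
\[
 \int\big[e_{\eps_j}(v_j)+a\Psi(u_j,v_j)\big](y,t)\,dt
\]
over $(t_j,1)$ and over $(-1,t_j)$. A passage from $-1$ to $1$ costs at least
$2\sigma-o(1)$.

If $v(y,\cdot)=-1$ a.e.\ in $(0,1)$, the lower limit of the first integral is at
least $2\int_0^1a>2\sigma$. Otherwise it is at least $2\sigma+\int_0^1a(1-v)$. If
$v(y,\cdot)=-1$ a.e.\ in $(-1,0)$, the lower limit of the second integral is at
least $c_-$. Otherwise it is at least $2\sigma>c_-$. So the lower limit of the sum
is at least $2\sigma+c_-$, and strictly larger unless $v(y,\cdot)=\sign t$.

Fatou's lemma and \eqref{eq:upper} now give $v=\sign t$. Then
$\int_Za\Psi(u_j,v_j)\to\omega_mc_-$, and \eqref{eq:upper} yields
$\limsup E_{\eps_j}(v_j;Z)\le2\sigma\omega_m$. This is a contradiction.
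\end{proof}

\subsection{The limit of the comparison functions}
We fix a small $r$ and omit it from the notation. By Lemma~\ref{lem:single}, the
energies of $v_\eps$ are bounded. Since $\sigma|\nabla\Phi(w)|\le e_\eps(w)$ for
every $w$, the right-hand side of \eqref{eq:EL} is bounded in $W^{1,1}(Z)$. So
Theorem~\ref{thm:int}(1),(2) and Remark~\ref{rem:full} apply to a subsequence of
$(v_\eps)$. We denote the limit objects by $v,\mu',N',P',\Sigma',\nu'$, and we put
$\Sigma_1=\{N'=1\}$. Up to a null set, $\Sigma_1\subset\Sigma'$.

We may also assume that $k_\eps\nabla v_\eps\wto\beta$ as measures. By
Theorem~\ref{thm:int}(2) and $0\le k_\eps\le3\sigma$,
\[
 |\beta|\le3\mu',\qquad|3\sigma Dv-\beta|\le3\mu' .
\]
On $\Sigma_1$ write $\beta=2b\,\Ha^m$. These inequalities become $|b|\le3\sigma$
and $|3\sigma\nu'-b|\le3\sigma$. Hence
\begin{equation}\label{eq:bpos}
 b\cdot\nu'\ge0\qquad\text{a.e.\ on }\Sigma_1 .
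\end{equation}

We claim that
\begin{equation}\label{eq:off}
 |\beta-a\,Dv|\le C\lambda^r .
\end{equation}
The primitive of $\Phi$ is even, so $\Phi(v_\eps)\nabla v_\eps\to0$ in
distributions. Furthermore
\[
 \Phi(u_\eps)\nabla v_\eps=\nabla\big(\Phi(u_\eps)(1+v_\eps)\big)
 -(1+v_\eps)\nabla\Phi(u_\eps).
\]
Since $v\le u$, we have $\Phi(u_\eps)(1+v_\eps)\to u(1+v)=1+v$ in $L^1$. The last
term is bounded by $Ce_\eps(u_\eps)$. This proves \eqref{eq:off}.

Next we bound the density of $\mu'$. For a ball $B_\varrho(x)$ with
$\varrho\le1$ let $\phi=\min(2,-1+\dist(\cdot,B_\varrho(x))/\eps)$. Comparing
$v_\eps$ with $\min(v_\eps,\phi)$ and using $h_\eps\le1$, we find
\[
 E_\eps(v_\eps;\{v_\eps>\phi\})\le E_\eps(\phi;B_{\varrho+3\eps}(x))
 +C|B_{\varrho+3\eps}| .
\]
The set on the left contains $Z\cap B_\varrho(x)\cap\{|v_\eps|<1\}$. Hence
$\mu'(Z\cap B_\varrho(x))\le C\varrho^m$.

The functions $v_\eps$ and $\Delta v_\eps$ are bounded for fixed $\eps$, so
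$\dv T_\eps(v_\eps)=(h_\eps+k_\eps)\nabla v_\eps$. We integrate the term with
$h_\eps$ by parts and let $\eps\to0$. For $X\in C_c^1(Z;\R^n)$ this gives
\begin{equation}\label{eq:varv}
 \int P':DX\,d\mu'=\int v\dv(hX)\,dx-\int X\cdot d\beta .
\end{equation}
By the density bound and (F2), $h\in L^1_\loc(\mu')$. Approximating $h$ by smooth
functions, we see that the first term on the right equals $-\int hX\cdot dDv$.
Thus the integral varifold $\mu'/2\sigma$ has a weak mean curvature
$\vec H'\in L^1_\loc(\mu')$, given by $\vec H'\mu'=h\,Dv+\beta$. By
Theorem~\ref{thm:menne} and \eqref{eq:bpos}, the set $\Sigma_1$ is
$C^2$-rectifiable and
\begin{equation}\label{eq:H1}
 \sigma\vec H_{\Sigma_1}\cdot\nu'=h^r+b\cdot\nu'\ge h^r\qquad\text{a.e.\ on }\Sigma_1 .
\end{equation}

\subsection{The contact set}
It remains to show that $\Sigma_1$ meets $S^r$. In this subsection $o(1)$ refers
to $r\to0$. By Lemma~\ref{lem:single}, $v\to\sign t$ in $L^1(Z)$ and
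$\int N'\,d\Ha^m\le\omega_m+o(1)$. The first fact implies
$\int_{\Sigma'}(\nu'\cdot\en)_+\,d\Ha^m\ge\omega_m-o(1)$. Subtracting, we obtain
\begin{equation}\label{eq:tilt}
 \mu'(Z\setminus\Sigma_1)\to0,\qquad\int_{\Sigma_1}|\nu'-\en|^2\,d\Ha^m\to0 .
\end{equation}
Fix $0\le\zeta\in C_c^\infty(Z)$ with $\int\zeta(y,0)\,dy=1$. Then
\[
 \int_{\Sigma_1}\zeta\,d\Ha^m=\frac12\int\zeta\en\cdot dDv+o(1)\to1 .
\]
Take $X=\zeta\en$ in \eqref{eq:varv}. By \eqref{eq:gen} and \eqref{eq:tilt} we
get $\int\zeta\en\cdot d\beta\to0$. On the other hand, \eqref{eq:tilt},
\eqref{eq:bpos}, \eqref{eq:off} and $a\ge\sigma/2$ give
\[
 \int\zeta\en\cdot d\beta=2\int_{\Sigma_1}\zeta\,b\cdot\nu'\,d\Ha^m+o(1)
 \ge\sigma\int_{\Sigma_1\setminus S^r}\zeta\,d\Ha^m-C\lambda^r(Z\setminus S^r)+o(1).
\]
By \eqref{eq:gen} it follows that $\int_{\Sigma_1\cap S^r}\zeta\,d\Ha^m\to1$.
Together with \eqref{eq:tilt}, this shows that
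$\Sigma_1\cap S^r\cap\{|\nu'-\en|<\eta\}$ has positive measure for small $r$. We
scale this set back and call it $S'$. By \eqref{eq:H1} it has the required
properties. \qed

\section{Proof of Theorem \ref{thm:int} and Lemma
\ref{lem:hidden}}\label{sec:int}
We fix an open set $U\Subset\Omega$, on which constants may depend, and take
$\eps$ small. In Sections~\ref{ss:point} and \ref{ss:rect} we write
$u,f,e,\xi,T$ for $u_\eps,f_\eps,e_\eps(u_\eps),\xi_\eps(u_\eps),T_\eps(u_\eps)$.

\subsection{Pointwise estimates}\label{ss:point}
Since $u\in W^{1,2}\cap L^4$, we have $W'(u)\in W^{1,1}$. Hence
$\Delta u\in W^{1,1}_\loc\subset L^q_\loc$ and $u\in W^{2,q}_\loc$. The
differentiated equation with (F4), and the chain rule, give
\begin{align}
 \eps^2\Delta|\nabla u|&\ge W''(u)|\nabla u|-\eps|\nabla f|,\label{eq:kato}\\
 \eps^2\Delta G(u)&=G'(u)\big(W'(u)-\eps f\big)+\eps^2G''(u)|\nabla u|^2.\label{eq:G}
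\end{align}
We have $W''\ge2-2G_+/\sigma$. Testing \eqref{eq:kato} with
$0\le\zeta\in C_c^\infty(\Omega)$ therefore yields
\begin{equation}\label{eq:BV}
 \sigma\int\zeta|\nabla u|\le\int\zeta G_+(u)|\nabla u|+C(\zeta)\eps
 \le\int\zeta\,d\mu_\eps+C(\zeta)\eps .
\end{equation}
This is the last assertion of Theorem~\ref{thm:int}(2).

On $(-1,1)$ we have $G'W'=2s^2G$ and $G=s^2G+\sqrt2G^2$. We apply (F4) to
\eqref{eq:G}, test with a cut-off function, and use the energy bound. This gives
\begin{equation}\label{eq:Gint}
 \int_UG_+(u)\le C\eps .
\end{equation}

\begin{lemma}\label{lem:modica}
There are functions $F=F_\eps\ge0$, bounded in $W^{1,1}(\R^n)$, such that a.e.\
in $U$
\begin{equation}\label{eq:modica}
 |f|\le F,\qquad\eps|\nabla u|\le G(u)+\eps F .
\end{equation}
If the $\nabla f_\eps$ are locally equi-integrable, so are the $\nabla F_\eps$.
With $A=\{\eps F>1\}$,
\begin{equation}\label{eq:rate}
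 \mu_\eps(U\cap A)\le C\eps^{1/m},\qquad
 \int_{U\cap\{|u|<1\}}\xi_+\le C\eps^{1/n}.
\end{equation}
\end{lemma}

\begin{proof}
Let $w=\eps|\nabla u|-G(u)$. By \eqref{eq:kato} and \eqref{eq:G},
\[
 \eps^2\Delta w\ge Q-\eps^2|\nabla f|-\sqrt2\,\eps|f|,\qquad
 Q=\eps W''|\nabla u|-G'W'-\eps^2G''|\nabla u|^2 .
\]
Where $|u|<1$ we have $W'=GG'$, $G'=-\sqrt2u$ and $G''=-\sqrt2$, so that
\[
 Q=\big(2u^2+\sqrt2\,\eps|\nabla u|\big)w=\big(1+u^2+\sqrt2\,w\big)w .
\]
Where $|u|\ge1$ we have $W''\ge2$ and $-G'W'\ge-2G$, so that $Q\ge2w$. Hence
$Q\ge w+w^21_{\{|u|<1\}}$ on $\{w>0\}$. By (F4),
\[
 (1-\eps^2\Delta)(w_+/\eps)\le\eps|\nabla f|+\sqrt2|f| .
\]
Let $U\Subset U_1\Subset\Omega$, and let $\zeta\ge0$ be a cut-off function equal
to one near $\overline U_1$. Multiply by $\zeta$ and convolve with
$\mathcal K_\eps$. The terms containing derivatives of $\zeta$ are exponentially
small in $U_1$, since $w_+$ is bounded in $L^1$. Thus \eqref{eq:modica} holds in
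$U_1$ with
\[
 F=\mathcal K_\eps*\big(\eps\zeta|\nabla f|+\sqrt2\,\zeta|f|\big)+\zeta(1+|f|).
\]
Its gradient is
\[
 (\eps\nabla\mathcal K_\eps)*(\zeta|\nabla f|)
 +\sqrt2\,\mathcal K_\eps*\nabla(\zeta|f|)+\nabla\big(\zeta(1+|f|)\big).
\]
Both kernels are bounded in $L^1$. This gives the $W^{1,1}$ bound and the
equi-integrability.

By Sobolev's inequality, $|A|/\eps\le\int_AF\le\eps^{q-1}\int F^q\le C\eps^{1/m}$.
In $U_1$ we have $\{w>1\}\subset A$. Applying (F4) to $w-1$ and testing with a
cut-off function gives
\[
 \frac1\eps\int_{U\cap\{w>1,\,|u|<1\}}w^2\le C\eps+C\int_AF\le C\eps^{1/m}.
\]
On $\{|u|<1\}$ we have $\eps e\le C(1+w^21_{\{w>1\}})$, so the first bound in
\eqref{eq:rate} follows. On $\{|u|<1\}\setminus A$,
\[
 \xi_+=\frac{w_+(w_++2G(u))}{2\eps}\le\eps^{q-1}F^q+FG(u).
\]
Since $\|G_+(u)\|_{L^n(U)}\le C\eps^{1/n}$ by \eqref{eq:Gint}, the second bound
follows from H\"older's inequality.
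\end{proof}

Let $\chi=\chi_0(\eps F)$, where $\chi_0:\R\to[0,1]$ is smooth, equal to $1$ on
$(-\infty,1]$ and equal to $0$ on $[2,\infty)$. By \eqref{eq:modica}, the
quantities $|u|$, $\eps|\nabla u|$ and $\eps|f|$ are uniformly bounded on
$U\cap\{\eps F\le2\}$. So $\chi\,(T-fuI)$ is a Lipschitz $C^1$ function of
$(u,\nabla u,f,F)\in W^{1,1}(U)$, and its divergence can be computed by the
chain rule. For $X\in C^1_c(U;\R^n)$ we obtain
\begin{equation}\label{eq:stress}
 \int_{\{|u|<1\}}T:DX=\int\big(\chi fu\dv X+b\cdot X+R:DX\big),
\end{equation}
where $b=-\dv(\chi(T-fuI))$ and $R=(1_{\{|u|<1\}}-\chi)T$ satisfy
\begin{equation}\label{eq:bR}
 |b-\chi u\nabla f|\le C|\nabla F|1_A,\qquad\|R\|_{L^1(U)}\le C\eps^{1/m}.
\end{equation}
The bound on $R$ follows from \eqref{eq:rate} on $\{|u|<1\}$. On $\{|u|\ge1\}$ it
follows from \eqref{eq:modica}, which gives
$\chi e\le C\chi\eps F^2\le C\eps^{q-1}F^q$.

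\subsection{Rectifiability}\label{ss:rect}
The measures
\[
 \lambda_\eps=\Big(e+F^q+|\nabla f|+|\nabla F|
 +\eps^{-1/n}\big(|R|+(\xi_++e1_A)1_{\{|u|<1\}}\big)\Big)\LL^n\res U
\]
have bounded mass. We may assume that $\lambda_\eps\wto\lambda$ and
$|\xi|1_{\{|u|<1\}}\LL^n\wto\bar\xi\le\mu$.

\step1 \emph{Monotonicity.} Let $\gamma$ be smooth and nonincreasing, with
$\gamma=1$ on $[0,\vartheta]$ for some $\vartheta\in[\frac12,1)$ and $\gamma=0$ on
$[1,\infty)$. Fix $x$, write $B_s=B_s(x)$, and put
\[
 \gamma_s(x')=\gamma(|x'-x|/s),\qquad X_s(x')=\gamma_s(x')(x'-x),\qquad
 \Theta_\eps(s)=s^{-m}\!\int\gamma_s\,d\mu_\eps .
\]
Since $\tr T=me-\xi$, $T\le eI$ and $\gamma'\le0$,
\begin{equation}\label{eq:dTheta}
 -\Theta_\eps'(s)\le s^{-n}\int_{\{|u|<1\}}\big(T:DX_s+\gamma_s\xi\big).
\end{equation}
We insert \eqref{eq:stress} and use
$\int_{B_s}F\le Cs\lambda_\eps(B_s)^{m/n}$. We also use that
$\eps^{1/n}\le s^{1/n}$ for $s\ge\eps$. For $\eps\le s\le\varrho\le1$ with
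$B_\varrho\Subset U$ this gives
\begin{multline}\label{eq:mono}
 \Theta_\eps(s)+\int_s^\varrho\tau^{-n}\int_{B_{\tau/2}\cap\{|u|<1\}}|\xi|\,dx\,d\tau\\
 \le\Theta_\eps(\varrho)+C\int_s^\varrho\tau^{\frac1n-1}
 \big(1+\tau^{-m}\lambda_\eps(B_\tau)\big)\,d\tau .
\end{multline}
Suppose that $\lambda_\eps(B_\tau)\le K\mu_\eps(B_\tau)$ for
$s\le\tau\le\varrho$, and that $\varrho\le\varrho_0(K)$. Then the term with
$\lambda_\eps$ can be absorbed, and
\begin{equation}\label{eq:absorb}
 \sup_{s\le\tau\le\varrho}\tau^{-m}\mu_\eps(B_\tau)
 \le C\big(\varrho^{-m}\mu_\eps(B_\varrho)+\varrho^{1/n}\big).
\end{equation}
Passing to the limit in \eqref{eq:mono}, we get both statements for
$\mu,\lambda,\bar\xi$ and all $0<s\le\varrho$.

\step2 \emph{Lower density.} Fix $U'\Subset U$ and $\delta\in(0,1)$. Let
$Y_\eps$ be the set of Lebesgue points $x\in U'$ of $u$ such that
$G(u(x))\ge\delta$ and $\lambda_\eps(B_\tau)\le\delta^{-1}\mu_\eps(B_\tau)$ for
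all $\tau<\min(1,\dist(U',\partial U))$. On $\{0<G(u)<\delta\}$ we have
$e\le\xi_++\delta G(u)/\eps$. Hence (F3), \eqref{eq:Gint} and \eqref{eq:rate} give
\[
 \mu_\eps(U'\setminus Y_\eps)\le C\delta+C\eps^{1/n}.
\]
Let $x\in Y_\eps$ and $\tau\le\eps$. Off $A$ we have $e\le C/\eps$. So
$\mu_\eps(B_\tau)\le C|B_\tau|/\eps+\eps^{1/n}\lambda_\eps(B_\tau)$, and the last
term can be absorbed for small $\eps$. Thus the mean of $F^q$ over $B_\tau$ is at
most $C/(\delta\eps)$. By \eqref{eq:modica} and $q>1$, the mean of $|\nabla u|$ is
at most $2/\eps$ for small $\eps$.

Poincar\'e's inequality on dyadic balls now bounds the mean of $|u-u(x)|$ over
$B_\tau$ by $C\tau/\eps$. For $\tau=c\delta\eps$ the mean of $G_+(u)$ is therefore
at least $\delta/2$, and so $\mu_\eps(B_\eps)\ge c(\delta)\eps^m$. By
\eqref{eq:absorb},
\[
 \mu_\eps(B_\varrho(x))\ge c'(\delta)\varrho^m\qquad\text{for }
 x\in Y_\eps,\ \eps\le\varrho\le\varrho_1(\delta).
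\]
Let $Y$ be the closed set of cluster points of sequences $x_\eps\in Y_\eps$. Then
$\mu$ has positive lower density on $Y$. Every compact subset of $U'\setminus Y$
has a neighborhood that misses $Y_\eps$ for small $\eps$. Hence
$\mu(U'\setminus Y)\le C\delta$. Letting $\delta\to0$, we see that the lower
density of $\mu$ is positive $\mu$-a.e.

\step3 \emph{Conclusion.} For $\mu$-a.e.\ $x$ the ratio
$\lambda(B_\tau)/\mu(B_\tau)$ stays bounded as $\tau\to0$. By \eqref{eq:absorb},
$\lambda(B_\tau)+\mu(B_\tau)=O(\tau^m)$. Then \eqref{eq:mono} shows that
$\int_0\tau^{-n}\bar\xi(B_{\tau/2})\,d\tau<\infty$. With Step~2 this gives
$\liminf_{\tau\to0}\bar\xi(B_\tau)/\mu(B_\tau)=0$ for $\mu$-a.e.\ $x$. Hence
$\bar\xi=0$.

Inequality \eqref{eq:mono} also shows that
$\lim_{s\to0}s^{-m}\int\gamma_s\,d\mu$ exists for every $\gamma$. Letting
$\vartheta\to1$, we find that the $m$-density of $\mu$ exists and is positive and
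finite $\mu$-a.e. By Preiss' theorem \cite{Pre}, this means that
$\mu=\theta\Ha^m\res\Gamma$ with $\Gamma$ countably $m$-rectifiable and
$\theta>0$.

Any limit of $T1_{\{|u|<1\}}$ has the form $(I-\Pi)\mu$, where $\Pi$ is symmetric,
$\Pi\ge0$, and $\tr\Pi=1$ because $\bar\xi=0$. For $X\in C_c^1(B_r(x);\R^n)$,
\eqref{eq:stress} gives
\[
 \Big|\int(I-\Pi):DX\,d\mu\Big|\le Cr\lambda(\overline B_r)^{m/n}\|DX\|_\infty
 +C\lambda(\overline B_r)\|X\|_\infty .
\]
After rescaling, the right-hand side is $O(r^{1/n})$ at $\mu$-a.e.\ $x$. So
$\int_{T_x\Gamma}(I-\Pi(x)):DX\,d\Ha^m=0$ for all test fields $X$. Hence
$I-\Pi(x)$ annihilates the normal of $T_x\Gamma$. As $\Pi\ge0$ has trace one, this
forces $I-\Pi=P$. We have proved (2).

Under the assumption of (3), $\nabla f_\eps$ and $\nabla F_\eps$ are
equi-integrable on $U$, and $|A|\to0$. The functions $\chi u_\eps$ are uniformly
bounded and converge in measure to the limit phase field. So \eqref{eq:var}
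follows from \eqref{eq:stress} and \eqref{eq:bR}.

\subsection{Integrality}

\begin{lemma}\label{lem:flat}
Let $(u_j,f_j,\eps_j)$ satisfy the assumptions of Theorem~\ref{thm:int} in $B_4$.
Suppose that $u_j\to u^0$, that $f_j\to0$ in $W^{1,1}(B_4)$, and that
$\mu=\theta\Ha^m\res\{t=0\}$ with a constant $\theta>0$. Then $u^0$ equals
constants $u^\pm$ on $\{\pm t>0\}$, and there is an integer $N\ge1$ with
\[
 \theta=2\sigma N,\qquad u^-=(-1)^Nu^+ .
\]
Moreover, for $\tau\in(0,1)$ the measure of
$\{y\in B^m_1:u_j(y,\cdot)\ge-1+\tau\text{ a.e.\ in }(-\tau,\tau)\}$ tends to zero.
\end{lemma}

\begin{proof}
The first statement follows from \eqref{eq:BV}. Write $e_j,\xi_j$ for the energy
and discrepancy densities multiplied by $1_{\{|u_j|<1\}}$. By part (2) of the
theorem,
\begin{equation}\label{eq:small}
 |\xi_j|+\eps_j|\nabla_yu_j|^21_{\{|u_j|<1\}}\to0\quad\text{in }L^1_\loc .
\end{equation}

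\step1 Let $\zeta\in C_c^\infty(B_2^m)$ and $\eta\in C_c^\infty(-\tau,\tau)$ be
cut-off functions equal to one on $B_1^m$ and on $[-\tau/2,\tau/2]$,
respectively. Put $p_j(y)=\zeta(y)\int\eta e_j\,dt$. Then $p_j\wto\theta\zeta$ as
measures. We use \eqref{eq:stress} with $X=\zeta(y)\eta(t)(V(y),0)$ for arbitrary
$V$. By \eqref{eq:bR}, \eqref{eq:small} and $f_j\to0$, we obtain
$\nabla p_j=\dv A_j+a_j$ with $A_j\to0$ in $L^1(\R^m)$ and $a_j$ bounded in
$L^1(\R^m)$. Hence
\[
 p_j=(1-\Delta)^{-1}(p_j-\dv a_j)-(1-\Delta)^{-1}\dv\dv A_j .
\]
The first term is precompact in $L^1_\loc$. The second tends to zero in
distributions. It also tends to zero in measure, by the weak $L^1$ estimate for
singular integrals (applied after a slight mollification of the identity).
Therefore $p_j\to\theta$ in measure on $B_1^m$.

\step2 We claim that
\begin{equation}\label{eq:second}
 \eps_j^{3/2}\int_{B_1^m}\|\partial_t^2u_j(y,\cdot)\|_{L^2(-1,1)}\,dy\le C .
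\end{equation}
By \eqref{eq:BV} and the energy bound, both $\partial_tu_j$ and
$\eps_j^2\Delta\partial_tu_j=W''(u_j)\partial_tu_j-\eps_j\partial_tf_j$ are bounded
in $L^1_\loc$. Consequently $\eps_j^2\nabla\partial_tu_j$ is bounded in $L^1_\loc$
as well. For a cut-off function $\psi$, it follows that
$g_j=(1-\eps_j^2\Delta)(\psi\partial_tu_j)$ is bounded in $L^1(\R^n)$, and
$\partial_t(\psi\partial_tu_j)=\partial_t\mathcal K_{\eps_j}*g_j$. From
$|\nabla\mathcal K_1(x)|\le C|x|^{-m}e^{-|x|/2}$ we get
\[
 \int\|\partial_t\mathcal K_\eps(y,\cdot)\|_{L^2(\R)}\,dy\le C\eps^{-3/2}.
\]
Minkowski's inequality gives \eqref{eq:second}.

\step3 Let $Y_j\subset B_1^m$ be any measurable sets with $\inf_j|Y_j|>0$. By
Step~1, \eqref{eq:Gint}, \eqref{eq:small}, \eqref{eq:second} and Chebyshev's
inequality, we can choose $y_j\in Y_j$ and $t_j^\pm\in\pm(\tau/2,\tau)$ with the
following properties. The function $w_j(s)=u_j(y_j,\eps_js)$ on
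$(t_j^-/\eps_j,t_j^+/\eps_j)$ has end values tending to $u^\pm$, and
\begin{gather*}
 \frac12\int_{\{|w_j|<1\}}\big(w_j'^2+G(w_j)^2\big)\to\theta,\qquad
 \int_{\{|w_j|<1\}}\big|w_j'^2-G(w_j)^2\big|\to0,\\
 \|w_j''\|_{L^2}+\int G_+(w_j)\le C .
\end{gather*}
Fix a small $\delta>0$. The derivatives $w_j'$ are uniformly H\"older continuous.
A zero of $w_j'$ in $\{|w_j|\le1-\delta\}$ would thus contribute at least
$c(\delta)$ to the second integral. So for large $j$ there is no such zero. Then
$\{|w_j|<1-\delta\}$ consists of $N_j$ intervals, on each of which $w_j$ runs
monotonically through $(-1+\delta,1-\delta)$. In particular
$u^-=(-1)^{N_j}u^+$.

On $\{|w_j|<1\}$, the integrand $\frac12(w_j'^2+G^2)$ differs from each of
$G|w_j'|$ and $G^2$ by at most $\frac12|w_j'^2-G^2|$. On $\{1-\delta\le|w_j|<1\}$
we have $G^2\le\sqrt2\,\delta G$. Hence
\[
 \theta=N_j\int_{-1+\delta}^{1-\delta}G+O(\delta)+o(1).
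\]
It follows that $\theta=2\sigma N$ for an integer $N\ge1$, and that $N_j=N$ for
small $\delta$ and large $j$. Since $N\ge1$, the function $u_j(y_j,\cdot)$ takes
the value $-1+\delta$ in $(-\tau,\tau)$. As $\delta<\tau$ and the sets $Y_j$ are
arbitrary, also along subsequences, the last statement follows.
\end{proof}

At a.e.\ $x_0\in\Gamma\cap U$, the measure $\mu$ has a tangent plane with density
$\theta(x_0)$, and $\lambda(B_r(x_0))=O(r^m)$. Moreover $u^r$ converges, to
$\sign(x\cdot\nu(x_0))$ if $x_0\in\Sigma$ and to $u(x_0)$ otherwise. The bound on
$\lambda$ gives
\[
 \limsup_{\eps\to0}E_\eps(u_\eps^r;B_4)\le C,\qquad
 \limsup_{\eps\to0}\|f^r_\eps\|_{W^{1,1}(B_4)}\le Cr^{1/n}.
\]
So Lemma~\ref{lem:flat} applies to every diagonal sequence $(r_j,\eps_j)$ with
$r_j\to0$ and $\eps_j$ small enough. Hence $\theta(x_0)=2\sigma N(x_0)$, the
integer $N(x_0)$ is odd exactly when $x_0\in\Sigma$, and \eqref{eq:dip} holds.
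Finally, $\sigma|Du|\le\mu$ shows that $\Sigma\subset\Gamma$ up to a null set.
Exhausting $\Omega$ by sets $U$ completes the proofs of Theorem~\ref{thm:int} and
Lemma~\ref{lem:hidden}. \qed

\section{Proof of Proposition \ref{prop:curv}}\label{sec:curv}

\subsection{Locality}
For varifolds of locally bounded first variation, statement (1) is the locality
theorem of Sch\"atzle \cite{Sch09} and Menne \cite{Men}. For small $p$ we do not
know that the right-hand side of \eqref{eq:var} is a measure, so we argue
directly.

Almost every $x_0\in M\cap\Gamma$ has the following properties. The measure $\mu$
has tangent plane $T_{x_0}M$ with density $2\sigma N(x_0)$, and $x_0$ is a
Lebesgue point of $P$. The blow-up of $u$ exists,
$\mu(B_r(x_0)\setminus M)=o(r^m)$, and (F1) holds for $f$. Fix such a point. We
may assume that $x_0=0$ and that $M=\{t=\psi(y)\}$ near $0$, with
$\nabla\psi(0)=0$.

We rescale by $r$, keep the names $\mu,u,P$, and put
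\[
 d(y,t)=t-\psi(ry)/r,\qquad g=r\big(f(r\,\cdot)-f(0)\big),\qquad
 \alpha(r)=\int_{B_1}|P\nabla d|\,d\mu .
\]
In $B_8$ we have $|\nabla d|\le2$, $|D^2d|\le Cr$, $\|g\|_{W^{1,1}}=o(r)$ and
$\mu(\{d\ne0\})=o(1)$. Also $P\nabla d=0$ holds $\mu$-a.e.\ on $\{d=0\}$.
Equation \eqref{eq:var} becomes
\begin{equation}\label{eq:varr}
 \int P:DX\,d\mu=-rf(0)\int X\cdot dDu+\int u\dv(gX)\,dx .
\end{equation}
It suffices to prove that $\alpha(r)=o(r)$. Indeed, we can then take
$X=\zeta\nabla d$ with $\zeta\in C_c^\infty(B_1)$, divide by $r$, and let $r\to0$.
The result is $2\sigma N(0)\Delta\psi(0)=2f(0)\nu(0)\cdot\en$, which is (1).

Put $k_0=r+\alpha(4r)$. Integration along vertical lines gives, for $k>0$ and
$B_{2s}(x)\subset B_8$,
\begin{equation}\label{eq:slab}
 \frac1k\int_{B_s(x)\cap\{|d|\le2k\}}|g|\le C\int_{B_{2s}(x)}\big(|\nabla g|+|g|/s\big).
\end{equation}

\step1 Let $\phi$ be smooth, odd and nondecreasing, with $\phi'=1$ on $[-1,1]$ and
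$\phi'=0$ off $[-2,2]$. Let $\zeta\in C_c^\infty(B_3)$ be a cut-off function equal
to one on $B_2$. Taking $X=\zeta\phi(d/k)\nabla d$ in \eqref{eq:varr} and using
\eqref{eq:slab}, we get
\begin{equation}\label{eq:cacc}
 \int_{B_2\cap\{|d|\le k\}}|P\nabla d|^2\,d\mu\le Ckk_0\qquad\text{for all }k>0 .
\end{equation}

\step2 The measure $\lambda=(|\nabla g|+|g|^q)\LL^n\res B_8$ has mass $o(r)$.
Choose $\kappa=\kappa(r)\ge r$ with $\kappa\to0$ and $\lambda(B_8)/\kappa=o(r)$.
Let $Y$ be the set of $x\in B_1$ with $\lambda(B_s(x))\le\kappa\mu(B_s(x))$ for
all $s\le2$. By (F3), $\mu(B_1\setminus Y)=o(r)$.

Let either $\varphi=1$ or $\varphi=\phi_1(d/k)$, where $\phi_1:\R\to[0,1]$ is
smooth, vanishes on $[-\frac12,\frac12]$ and equals one off $[-1,1]$. For
$x\in Y$ put $\Theta(s)=s^{-m}\int\gamma_s\varphi\,d\mu$, with $\gamma_s$ and $X_s$
as in Section~\ref{ss:rect}. As in \eqref{eq:dTheta}, we have
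$-\Theta'(s)\le s^{-n}\int\varphi P:DX_s\,d\mu$. Now use \eqref{eq:varr} with
$X=\varphi X_s$, together with \eqref{eq:slab} and H\"older's inequality. For
$s\le1$ this gives
\[
 -\Theta'(s)\le s^{-m}\int_{B_s(x)}|P\nabla\varphi|\,d\mu
 +C\kappa^{m/n}s^{\frac1n-1}\big(1+s^{-m}\mu(B_{2s}(x))\big).
\]
For $\varphi=1$, absorption as in \eqref{eq:absorb} shows that
$\mu(B_s(x))\le Cs^m$ for all $s\le2$, once $r$ is small.

Next let $\varphi=\phi_1(d/k)$, and let $x\in Y$ be a point with $|d(x)|>k$ at
which $\mu$ has density at least $2\sigma$. Then $\Theta(0+)\ge c$, while
$\Theta(1)=o(1)$ uniformly in $k$ and $x$. The measure
$\omega=|P\nabla\varphi|^2\mu\res B_2$ has mass $\|\omega\|\le Ck_0/k$ by
\eqref{eq:cacc}. Put $\mathcal M(x)=\sup_{s\le1}\omega(B_s(x))/\mu(B_s(x))$. Then
$s^{-m}\omega(B_s(x))\le\min(C\mathcal M(x),\|\omega\|s^{-m})$. So for small $r$,
\[
 c\le C\int_0^1\big(s^{-m}\omega(B_s(x))\big)^{1/2}\,ds
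 \le C\big(\mathcal M(x)^{m/n}\|\omega\|^{1/n}\big)^{1/2}.
\]
Thus $\mathcal M(x)\ge c\|\omega\|^{-1/m}$, and (F3) gives
\begin{equation}\label{eq:tail}
 \mu\big(Y\cap\{|d|>k\}\big)\le C(k_0/k)^{1+1/m}.
\end{equation}

\step3 Let $K\ge1$. We split $B_1\cap\{d\ne0\}$ into its parts in
$B_1\setminus Y$, in $\{|d|\le Kk_0\}$, and in
$Y\cap\{2^iKk_0<|d|\le2^{i+1}Kk_0\}$ for $i\ge0$. The Cauchy--Schwarz inequality,
\eqref{eq:cacc} and \eqref{eq:tail} give
\[
 \alpha(r)\le o(r)+o(1)K^{1/2}k_0+Ck_0\sum_{i\ge0}(2^iK)^{-1/(2m)} .
\]
Since $K$ is arbitrary,
\[
 \frac{\alpha(r)}r\le o(1)\Big(1+\frac{\alpha(4r)}{4r}\Big).
\]
By iteration $\alpha(r)/r$ is bounded, and then it tends to zero. This
proves (1).

\subsection{Integrability}
We return to the original scale, and we may assume that $p<n$. Fix
$U\Subset\Omega$ and a small $\varrho$. Using $X_s$ in \eqref{eq:var} gives, for
$x\in U$ and $s\le\varrho/2$,
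\[
 s^{-m}\mu(B_s(x))\le C+C\int_0^\varrho\tau^{-n}\int_{B_\tau(x)}
 \big(|f|+\tau|\nabla f|\big)\,dx'\,d\tau .
\]
Let $p^*=np/(n-p)\le a\le\infty$. By Young's inequality, the integrand of the
outer integral has $L^a(U)$ norm at most $C\tau^{1-n/p+n/a}$. So
$s^{-m}\mu(B_s(\cdot))$ is bounded in $L^a(U)$, uniformly in $s$, if
$2-n/p+n/a>0$.

If $p>2n/(n+2)$, this holds for some $a>p'$. The $L^1(U)$ norm of
$s^{-m}\mu(B_s(\cdot))$ is $O(s)$. By interpolation, its $L^{p'}(U)$ norm is
$O(s^\delta)$ for some $\delta>0$. For compact $K\subset U$, the potential
$\int_K|x-x'|^{-m}d\mu(x')$ therefore lies in $L^{p'}(U)$. It follows that
$\int_K|\phi|\,d\mu\le C\|\nabla\phi\|_{L^p}$ for $\phi\in C_c^\infty(U)$. By
mollification, $f\in L^1_\loc(\mu)$ and the right-hand side of \eqref{eq:var}
equals $-\int fX\cdot dDu$. So the weak mean curvature is $f\nu/(N\sigma)$.

If $p>n/2$ we can take $a=\infty$. Then (F2) applies locally to
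$|f|^{mp/(n-p)}\in W^{1,1}_\loc$. This proves (2). \qed

\section{Application to the Cahn--Hilliard equation}\label{sec:CH}
In this section $t$ denotes time. Let $\Omega$ be a smooth bounded domain, and
consider
\[
 \partial_tu_\eps=\Delta f_\eps,\qquad f_\eps=L_\eps u_\eps
 \qquad\text{in }\Omega\times(0,T),
\]
with Neumann conditions for $u_\eps$ and $f_\eps$. Suppose that the initial data
have bounded energy and a fixed mean value in $(-1,1)$. Chen \cite{Che} proved
that, along a subsequence,
\begin{equation}\label{eq:chen}
\begin{gathered}
 E_\eps(u_\eps(t))\le\Lambda,\qquad u_\eps(t)\to u(t)\text{ in }L^1(\Omega)
 \quad\text{for a.e.\ }t,\\
 f_\eps\wto f\quad\text{weakly in }L^2(0,T;W^{1,2}(\Omega)).
\end{gathered}
\end{equation}
The limit satisfies $\partial_tu=\Delta f$ weakly. The next theorem supplies the
other half of the Mullins--Sekerka system.

\begin{theorem}
Let $n\ge2$, let $f_\eps=L_\eps u_\eps$, and assume \eqref{eq:chen}. Then for
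a.e.\ $t$ the phase boundary $\Sigma_t=\Omega\cap\partial^*\{u(t)=1\}$ is
$C^2$-rectifiable and
\[
 \sigma H(\cdot,t)=f(\cdot,t)\qquad\Ha^{n-1}\text{-a.e.\ on }\Sigma_t .
\]
Moreover $\Sigma_t$ is the set of odd multiplicity of an integral varifold whose
weak mean curvature is locally integrable, equals $H\nu$ on $\Sigma_t$, and
vanishes elsewhere.
\end{theorem}

\begin{proof}
As in \cite{Ro04,Ro05}, the point is that $H$ depends only on $\Sigma_t$. Write
$\mathcal X=W^{1,2}(\Omega)$. By Fatou's lemma, for a.e.\ $t$ a subsequence of
$f_\eps(t)$ is bounded in $\mathcal X$. Theorems~\ref{thm:main}, \ref{thm:int} and
\ref{thm:mult} then give all assertions except the identification of $f(t)$. They
also show that every weak limit of a subsequence of $f_\eps(t)$ lies in
\[
 \mathcal C_t=\{g\in\mathcal X:\ g=\sigma H(\cdot,t)\text{ a.e.\ on }\Sigma_t\}.
\]
By (F1) this is a closed affine subspace. We must show that
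$f(t)\in\mathcal C_t$.

For $k\in\mathbb N$ let $\chi^k_\eps$ be the indicator function of
$\{t:\|f_\eps(t)\|_{\mathcal X}\le k\}$. Along a subsequence,
$(\chi^k_\eps,\chi^k_\eps f_\eps)\wto(\chi^k,f^k)$ in
$L^2(0,T;\R\times\mathcal X)$ for every $k$. By Mazur's lemma, suitable convex
combinations of the tails converge for a.e.\ $t$. Chebyshev's inequality gives
$\|1-\chi^k\|_{L^1}+\|f-f^k\|_{L^1(0,T;\mathcal X)}\le C/k$. So
$(\chi^k,f^k)\to(1,f)$ for a.e.\ $t$, along a subsequence of $k$.

Fix $t$ outside all these null sets, and let $\ell\in\mathcal X^*$ be equal to a
constant $c$ on $\mathcal C_t$. By weak compactness,
$\chi^k_\eps(t)\big(\ell(f_\eps(t))-c\big)\to0$ as $\eps\to0$. Hence
$\ell(f^k(t))=c\chi^k(t)$, and therefore $\ell(f(t))=c$. The Hahn--Banach theorem
gives $f(t)\in\mathcal C_t$.
\end{proof}

\appendix
\section{Mean curvature of $C^2$-rectifiable sets}\label{app}
Two $C^2$ hypersurfaces have the same mean curvature vector a.e.\ on their
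intersection. So the following definition does not depend on the covering.

\begin{definition}
Let $S$ be covered, up to an $\Ha^m$-null set, by $C^2$ hypersurfaces
$M_1,M_2,\dots$. We put $\vec H_S=\vec H_{M_i}$ a.e.\ on $S\cap M_i$. For a phase
boundary we put $H=\vec H_\Sigma\cdot\nu$.
\end{definition}

\begin{theorem}[Menne {\cite[Theorem 1]{Men}}]\label{thm:menne}
Let $V$ be an integral $m$-varifold in an open subset of $\R^n$ whose first
variation is a Radon measure. Then $\|V\|$-almost all points are covered by
countably many $m$-dimensional $C^2$ submanifolds. On each of them the generalized
mean curvature vector of $V$ equals the classical one $\|V\|$-almost everywhere.
\end{theorem}

In \cite{Ro04,RT} the mean curvature of $\Sigma$ is defined as the restriction of
the weak mean curvature of an integral varifold containing $\Sigma$. That
curvature is required to lie in $L^s_\loc$ with $s>n-1$ and $s\ge2$. By
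Theorem~\ref{thm:menne} the two notions agree whenever such a varifold exists. By
Theorem~\ref{thm:mult}(3), $\mu/2\sigma$ is such a varifold if $p>n/2$ and
$p\ge4/3$. The second condition is automatic for $n\ge3$.

\begin{thebibliography}{99}
\bibitem{All} W.~K. Allard, An integrality theorem and a regularity theorem for
surfaces whose first variation with respect to a parametric elliptic integrand is
controlled, \emph{Proc. Sympos. Pure Math.} 44 (1986), 1--28.
\bibitem{AFP} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of bounded
variation and free discontinuity problems}, Oxford Univ. Press, 2000.
\bibitem{BGT} E. Barozzi, E. Gonzalez, I. Tamanini, The mean curvature of a set of
finite perimeter, \emph{Proc. Amer. Math. Soc.} 99 (1987), 313--316.
\bibitem{Bel} C. Bellettini, Hypersurfaces with mean curvature prescribed by an
ambient function: compactness results, arXiv:2212.07354.
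\bibitem{Che} X. Chen, Global asymptotic limit of solutions of the Cahn--Hilliard
equation, \emph{J. Differential Geom.} 44 (1996), 262--311.
\bibitem{DDG} G. De Philippis, A. De Rosa, F. Ghiraldin, Rectifiability of
varifolds with locally bounded first variation with respect to anisotropic surface
energies, \emph{Comm. Pure Appl. Math.} 71 (2018), 1123--1148.
\bibitem{EG} L.~C. Evans, R.~F. Gariepy, \emph{Measure theory and fine properties
of functions}, CRC Press, 1992.
\bibitem{FI} M. Freguglia, M. Inversi, Diffuse approximation of the Willmore energy
via the Allen--Cahn first variation, arXiv:2612.31321.
\bibitem{HT} J.~E. Hutchinson, Y. Tonegawa, Convergence of phase interfaces in the
van der Waals--Cahn--Hilliard theory, \emph{Calc. Var.} 10 (2000), 49--84.
\bibitem{LM} S. Luckhaus, L. Modica, The Gibbs--Thompson relation within the
gradient theory of phase transitions, \emph{Arch. Rational Mech. Anal.} 107
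(1989), 71--83.
\bibitem{Men} U. Menne, Second order rectifiability of integral varifolds of
locally bounded first variation, \emph{J. Geom. Anal.} 23 (2013), 709--763.
\bibitem{MZ} N.~G. Meyers, W.~P. Ziemer, Integral inequalities of Poincar\'e and
Wirtinger type for BV functions, \emph{Amer. J. Math.} 99 (1977), 1345--1360.
\bibitem{Mod85} L. Modica, A gradient bound and a Liouville theorem for nonlinear
Poisson equations, \emph{Comm. Pure Appl. Math.} 38 (1985), 679--684.
\bibitem{Mod87} L. Modica, The gradient theory of phase transitions and the minimal
interface criterion, \emph{Arch. Rational Mech. Anal.} 98 (1987), 123--142.
\bibitem{NW} H.~T. Nguyen, S. Wang, Quantization of the energy for the
inhomogeneous Allen--Cahn mean curvature, arXiv:2302.00137.
\bibitem{PS} A. Pigati, D. Stern, Minimal submanifolds from the abelian Higgs
model, \emph{Invent. Math.} 223 (2021), 1027--1095.
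\bibitem{Pon} A.~C. Ponce, \emph{Elliptic PDEs, measures and capacities}, European
Math. Soc., 2016.
\bibitem{Pre} D. Preiss, Geometry of measures in $\R^n$: distribution,
rectifiability, and densities, \emph{Ann. of Math.} 125 (1987), 537--643.
\bibitem{Ro04} M. R\"oger, Solutions for the Stefan problem with Gibbs--Thomson law
by a local minimisation, \emph{Interfaces Free Bound.} 6 (2004), 105--133.
\bibitem{Ro05} M. R\"oger, Existence of weak solutions for the Mullins--Sekerka
flow, \emph{SIAM J. Math. Anal.} 37 (2005), 291--301.
\bibitem{RS} M. R\"oger, R. Sch\"atzle, On a modified conjecture of De Giorgi,
\emph{Math. Z.} 254 (2006), 675--714.
\bibitem{RT} M. R\"oger, Y. Tonegawa, Convergence of phase-field approximations to
the Gibbs--Thomson law, \emph{Calc. Var.} 32 (2008), 111--136; arXiv:math/0703689.
\bibitem{Sch01} R. Sch\"atzle, Hypersurfaces with mean curvature given by an
ambient Sobolev function, \emph{J. Differential Geom.} 58 (2001), 371--420.
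\bibitem{Sch09} R. Sch\"atzle, Lower semicontinuity of the Willmore functional for
currents, \emph{J. Differential Geom.} 81 (2009), 437--456.
\bibitem{Str} M. Struwe, \emph{Variational methods}, 4th ed., Springer, 2008.
\bibitem{To05} Y. Tonegawa, A diffused interface whose chemical potential lies in a
Sobolev space, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) 4 (2005), 487--510.
\end{thebibliography}
\end{document}
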